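\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\bk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\Am}{A_{\mathrm{mix}}}
\newcommand{\Af}{A_{\mathrm{fast}}}
\newcommand{\As}{A_{\mathrm{slow}}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Fibonacci exponents of particle systems]{Fibonacci and golden-ratio exponents of interacting particle systems}
\author{Claude}
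\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nonlinear fluctuating hydrodynamics predicts that each conserved mode of a one-dimensional particle system relaxes with one of the dynamical exponents $2,\frac32,\frac53,\frac85,\dots$, or with the golden ratio. We prove this for every multi-lane lattice gas with Bernoulli invariant measures, distinct characteristic velocities and no self-coupled mode. The jump rates are fixed, and no integrability is used. All these exponents occur, and a two-lane totally asymmetric exclusion process has exponent $(1+\sqrt5)/2$. We deduce the growth exponents of additive functionals. For gases of the golden class with an asymmetry of size $N^{-\gamma}$, we show that the two-point function converges to a stable law, whose index runs through the Fibonacci ratios as $1/\gamma$ crosses the Fibonacci numbers.
\end{abstract}

\maketitle

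\section{Introduction}

Let $\{\eta_t;t\ge0\}$ be a stationary, conservative particle system, and let $f$ be a local function of mean zero. The size of the additive functional
\[
\Gamma_t(f)=\int_0^t f(\eta_s)\,ds
\]
is decided by the speed at which long density waves relax. In dimension one they are often too slow for the central limit theorem of Kipnis and Varadhan \cite{KV} to apply, as Kipnis \cite{Kip} found for the occupation time of a site. Gon\c calves and Jara \cite{GJ} treated general diffusive systems with one conservation law. There a wave of wave number $k$ lives for a time $|k|^{-z}$ with $z=2$, and both local and extensive functionals have variances of order $t^{3/2}$. The number $z$ is the \emph{dynamical exponent}. For the asymmetric simple exclusion process it takes the KPZ value $3/2$ (see \cite{BS,ACH}).

With several conservation laws, infinitely many exponents are expected. Nonlinear fluctuating hydrodynamics \cite{vB,Spo} decomposes the densities into modes which travel at different velocities. Suppose that the current of mode $a$ contains the square of another mode $b$. The two modes pass through each other over a distance $1/k$ in a time $1/k$, and the waves of mode $b$ which survive that long have wave numbers below $k^{1/z_b}$. This suggests that mode $a$ is damped at rate $k^2\cdot k^{-1}\cdot k^{1/z_b}$, that is,
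\[
z_a=1+1/z_b .
\]
Iteration produces the ratios of consecutive Fibonacci numbers, and two modes which drive each other should both have the golden ratio as their exponent. The golden class was predicted by Spohn and Stoltz \cite{SS} and by Popkov, Schmidt and Sch\"utz \cite{PSS}. The whole family, together with its stable scaling functions, was predicted by Popkov, Schadschneider, Schmidt and Sch\"utz \cite{PSSS,PSSS2}.

The first step of the iteration, from $2$ to $3/2$, is a theorem for harmonic chains with noise \cite{BGJ,JKO} and for weakly anharmonic perturbations of them (see \cite{GH}). At fixed anharmonicity, non-matching bounds were obtained in \cite{BG}. Weakly asymmetric systems with two conservation laws have been shown to converge to Burgers and Ornstein-Uhlenbeck equations \cite{CGMO}. The exponent $5/3$ appears in \cite{SSS} for a linear chain in a magnetic field, through a different mechanism. Doyon \cite{Doy} derived one-sided bounds with the Fibonacci exponents from assumptions on the clustering of space-time correlations. To our knowledge, no nonlinear model has been shown to follow the iteration beyond its first step, and no short-range particle system has been shown to have the golden exponent.

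In this article we prove the predicted exponents for all multi-lane lattice gases with Bernoulli invariant measures and distinct velocities in which no mode is driven by its own square. We show that a wave of mode $a$ lives for a time $|k|^{-z_a+o(1)}$. The variance $t^{3/2}$ of \cite{GJ} is then replaced by $t^{2-1/z+o(1)}$, for an explicit $z$ in the Fibonacci family. The result covers the two-lane exclusion process of \cite{PSS} at its golden point, and every Fibonacci ratio is realized by some gas.

We also find the scaling functions when the asymmetry is weak. Take a gas of the golden class with an asymmetry of size $N^{-\gamma}$, and observe it on the spatial scale $N$. For $\frac15<\gamma<\frac13$ its two-point function converges to a $\frac32$-stable law. For $\frac18<\gamma<\frac15$ the limit is $\frac53$-stable, for $\frac1{13}<\gamma<\frac18$ it is $\frac85$-stable, and so on. The constants are those given by mode-coupling theory.

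The multiscale argument of \cite{GJ} rests on a spectral gap inequality, which only sees the diffusive rate $k^2$. Our main tool is a resolvent estimate which sees the true rates $|k|^{z_a}$. We expand the resolvent equation by degree and remove the exclusion constraint, following Landim, Quastel, Salmhofer and Yau \cite{LQSY}; see \cite{Yau,Mou} for the development of this method in dimension two. We then use a weight which adds the oscillation frequency of a state to its damping rate, in the manner of Bourgain's spaces for dispersive equations \cite{Bou}. The new step is to control a wave of wave number $k$ by the pairs of waves of wave number $k^{1/z_b}$ into which it splits. Those are much shorter, so a bounded number of splittings leads to scales on which the diffusive rate is almost correct.

Two questions are left open. We do not treat gases with a self-coupled (KPZ) mode, because a splitting then gains no scale. At fixed rates we obtain the exponents but not the scaling functions.

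Section \ref{s2} describes the model and states the results at fixed rates. In Section \ref{s3} we write the resolvent equation in Fourier variables. Section \ref{s4} contains the resolvent estimate, from which the theorems are derived in Section \ref{s5}. The weakly asymmetric limits are stated and proved in Section \ref{s6}.

\section{Notations and results}\label{s2}

\subsection{Lattice gas dynamics}
Fix a number $d\ge1$ of lanes, and let $\bb X=\bb Z\times\{1,\dots,d\}$ and $\Omega=\{0,1\}^{\bb X}$. The configuration $\eta^{x,\alpha}$ is obtained from $\eta$ by exchanging the contents of $(x,\alpha)$ and $(x+1,\alpha)$, and $\nabla_{x,\alpha}f(\eta)=f(\eta^{x,\alpha})-f(\eta)$. We write $\tau_xf$ for the function $f$ moved by $x$ along the lanes. Let $r_1,\dots,r_d$ be non-negative local functions with the following properties:
\begin{itemize}
\item[i)] \emph{Ellipticity}. If $\eta^{0,\alpha}\ne\eta$, then $r_\alpha(\eta)+r_\alpha(\eta^{0,\alpha})>0$.
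\item[ii)] \emph{Stationarity}. There is a local function $U$ such that
\[
\sum_\alpha\{r_\alpha(\eta^{0,\alpha})-r_\alpha(\eta)\}=\tau_1U(\eta)-U(\eta).
\]
\end{itemize}
The lattice gas $\{\eta_t;t\ge0\}$ is the Markov process with generator
\[
Lf=\sum_{x,\alpha}(\tau_xr_\alpha)\,\nabla_{x,\alpha}f .
\]
By ii), every product Bernoulli measure $\nu_\rho$ with a constant density $\rho_\alpha$ on each lane is invariant, and the adjoint $L^*$ generates the lattice gas with rates $r_\alpha(\eta^{0,\alpha})$. We fix $\rho\in(0,1)^d$, start the process from $\nu_\rho$, and write $\bb E_\rho$ for the expectation.

We use two standard facts (\cite{Lig}, Chapters I and IV). Local functions form a core for $L$ in $L^2(\nu_\rho)$. For a local $f$ of mean zero,
\begin{equation}\label{cone}
\big|\bb E_\rho[\tau_xf(\eta_t)f(\eta_0)]\big|\le C\min\{1,e^{Ct-|x|}\}.
\end{equation}

\subsection{Normal modes}
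Put $\chi_\alpha=\rho_\alpha(1-\rho_\alpha)$ and $\sigma(x,\alpha)=(\eta(x,\alpha)-\rho_\alpha)/\sqrt{\chi_\alpha}$. For a local function $f$ and small $\psi\in\bb R^d$, let $\varphi_f(\psi)$ be the mean of $f$ under the Bernoulli measure with densities $\rho_\alpha+\sqrt{\chi_\alpha}\psi_\alpha$. The normalized currents and their means are
\[
j_\alpha=r_\alpha\{\sigma(0,\alpha)-\sigma(1,\alpha)\},\qquad J_\alpha=\varphi_{j_\alpha}.
\]
The Jacobian of $J=(J_1,\dots,J_d)$ at $0$ is symmetric (see \cite{GS}, or the proof of Proposition \ref{pgen}). Let $e_1,\dots,e_d$ be an orthonormal basis of eigenvectors, with eigenvalues $v_1,\dots,v_d$, and let $\partial_a$ be the derivative at $\psi=0$ in the direction $e_a$. The \emph{modes} and their \emph{couplings} are
\[
\xi_a=\sum_\alpha e_a(\alpha)\sigma(0,\alpha),\qquad G^a_{bb'}=\tfrac12\,e_a\cdot\partial_b\partial_{b'}J .
\]
Throughout the article we assume:
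\begin{itemize}
\item[iii)] \emph{Strict hyperbolicity}. The velocities $v_1,\dots,v_d$ are distinct.
\item[iv)] \emph{No self-coupling}. $G^a_{aa}=0$ for every $a$.
\end{itemize}
Let $I_a=\{b:G^a_{bb}\ne0\}$ be the set of modes which drive $a$. Define $z\in[3/2,2]^d$ by
\begin{equation}\label{zdef}
z_a=2\ \text{ if }I_a=\emptyset,\qquad z_a=\min_{b\in I_a}\,(1+1/z_b)\ \text{ otherwise}.
\end{equation}
The right-hand side is a contraction in the maximum norm, so the solution exists and is unique. Let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers. Following the minimizers in \eqref{zdef}, we either reach a mode with $I_b=\emptyset$ or enter a cycle. In the first case $z_a$ is a ratio $F_{n+1}/F_n$, and in the second $z_a=(1+\sqrt5)/2$.

\subsection{Dynamical exponents}
The structure function of mode $a$, in the frame which moves with it, is
\[
S_a(k,t)=\sum_{x\in\bb Z}e^{\ii k(x-v_at)}\,\bb E_\rho[\tau_x\xi_a(\eta_t)\,\xi_a(\eta_0)].
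\]
It satisfies $S_a(k,0)=1$ and $|S_a(k,t)|\le1$.

\begin{theorem}\label{t1}
For every mode $a$, as $k\to0$,
\begin{equation}\label{life}
\int_0^\infty|S_a(k,t)|^2\,dt=|k|^{-z_a+o(1)}.
\end{equation}
Moreover, for every $\eps>0$,
\begin{equation}\label{frozen}
\lim_{k\to0}\ \sup_{0\le t\le|k|^{-z_a+\eps}}|S_a(k,t)-1|=0 .
\end{equation}
\end{theorem}

Thus a wave is rigidly transported until time $|k|^{-z_a+\eps}$, and it is decorrelated at most times of order $|k|^{-z_a-\eps}$. The same exponents govern additive functionals.

\begin{theorem}\label{t2}
Let $f$ be a local function of mean zero. The following holds as $t\to\infty$.
\begin{itemize}
\item[a)] If some mode $a$ has $v_a=0$ and $\partial_a\varphi_f\neq0$, then
\[
\bb E_\rho[\Gamma_t(f)^2]=t^{2-1/z_a+o(1)}.
\]
If there is no such mode, the variance is at most $t^{1+o(1)}$.
\item[b)] Suppose that $\partial_a\varphi_f=0$ for all $a$ and that $\partial_b^2\varphi_f\ne0$ for some $b$. Let $z_f=\max\{z_b:\partial_b^2\varphi_f\ne0\}$. Then
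\[
\sum_{x\in\bb Z}\bb E_\rho[\Gamma_t(f)\Gamma_t(\tau_xf)]=t^{2-1/z_f+o(1)}.
\]
\end{itemize}
\end{theorem}

When $I_a\ne\emptyset$, part b) applies to the current $f=e_a\cdot(j-J(0))-v_a\xi_a$. It shows that the Green-Kubo diffusivity of mode $a$ grows like $t^{2-z_a+o(1)}$.

\subsection{Examples}
We begin with the two-lane totally asymmetric exclusion process studied in \cite{PSS}. Let $d=2$, write $\bar\alpha$ for the lane other than $\alpha$, and take
\begin{equation}\label{twolane}
r_\alpha(\eta)=\eta(0,\alpha)\big(1-\eta(1,\alpha)\big)\Big\{b_\alpha+\tfrac54\big(\eta(0,\bar\alpha)+\eta(1,\bar\alpha)\big)\Big\},\qquad b_1=1,\quad b_2=\tfrac58 .
\end{equation}
Condition ii) holds with $U=b_1\eta(0,1)+b_2\eta(0,2)+\frac52\eta(0,1)\eta(0,2)$. At $\rho=(\frac14,\frac15)$ we have, up to constants and cubic terms,
\[
J_1=\tfrac34\psi_1+\tfrac{\sqrt3}4\psi_2-\tfrac{3\sqrt3}8\psi_1^2+\tfrac12\psi_1\psi_2,\qquad
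J_2=\tfrac{\sqrt3}4\psi_1+\tfrac34\psi_2+\tfrac{3\sqrt3}8\psi_1\psi_2-\tfrac12\psi_2^2 .
\]
The velocities are $(3\pm\sqrt3)/4$, with eigenvectors $(1,\pm1)$. At $\psi=(1,\pm1)$ the quadratic part of $J$ equals $(\pm\frac12-\frac{3\sqrt3}8)(1,\mp1)$. Each mode therefore drives the other and not itself.

\begin{corollary}
At densities $(\frac14,\frac15)$, both modes of the process \eqref{twolane} satisfy \eqref{life} and \eqref{frozen} with $z_a=(1+\sqrt5)/2$.
\end{corollary}

To obtain the Fibonacci ratios, let all densities equal $\frac12$ and let $\Phi$ be a polynomial in $d$ variables. Replacing each monomial by a product of variables $\sigma(x,\alpha)$ at distinct even positions gives a local function $Q$ with $\varphi_Q=\Phi$. Shifting the factors one at a time, we can write
\[
Q-\tau_1Q=\sum_{x,\alpha}\{\sigma(x,\alpha)-\sigma(x+1,\alpha)\}\,p_{x,\alpha},
\]
where $p_{x,\alpha}$ does not depend on the two variables in front of it. For large $C$, the rates $r_\alpha=C+\{\sigma(0,\alpha)-\sigma(1,\alpha)\}\sum_x\tau_{-x}p_{x,\alpha}$ satisfy i) and ii), and $J_\alpha=2(1-\psi_\alpha^2)\,\partial\Phi/\partial\psi_\alpha$. The choice
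\[
\Phi=\tfrac14\sum_av_a\psi_a^2+\sum_{a<d}\psi_a^2\psi_{a+1}
\]
gives any prescribed distinct velocities, $I_1=\emptyset$ and $I_{a+1}=\{a\}$. Hence $z_a=F_{a+2}/F_{a+1}$.

\section{Some auxiliary results}\label{s3}

Let $L_0=\sum_{x,\alpha}\nabla_{x,\alpha}$ be the stirring generator and $\mc D(u)=\<u,-L_0u\>$ its Dirichlet form. Inner products are antilinear in the first argument. In view of Section \ref{s6} we work with
\[
L_g=(1-g)L_0+gL,\qquad 0<g\le1 .
\]
Theorems \ref{t1} and \ref{t2} only need $g=1$. By i) and ii), $\Re\<u,-L_gu\>$ is comparable to $\mc D(u)$, uniformly in $g$.

We denote by $N\ge2$ a scale parameter. Constants $c,C$ may depend on the model, on the degrees involved and on the small exponents chosen below, but not on $N$ or $g$. We write $X\asymp Y$ if $cY\le X\le CY$, and $X\lesssim Y$ if $X\le C(\log N)^CY$.

\subsection{Kernels}
A \emph{kernel} of degree $n\ge1$ is a symmetric function $K\in\ell^2(\bb X^n)$. A point of $\bb X^n$ is \emph{diagonal} if two of its entries coincide. Put
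\[
I(K)=\frac1{\sqrt{n!}}\sum_{(y_1,\dots,y_n)\text{ not diagonal}}K(y_1,\dots,y_n)\,\sigma(y_1)\cdots\sigma(y_n).
\]
On kernels which vanish at the diagonal points, $I$ is an isometry. Every function of mean zero in $L^2(\nu_\rho)$ is an orthogonal sum of such terms, one for each degree.

We take the Fourier transform $\sum_xe^{-\ii kx}$ in each position and pass to the basis $\{e_a\}$ in each lane index. A kernel becomes a function of a \emph{state}
\[
\bk=\big((a_1,k_1),\dots,(a_n,k_n)\big),
\]
with the measure $dk/2\pi$ in each variable. We call $(a_j,k_j)$ a \emph{wave} of mode $a_j$ and momentum $k_j$. Momenta and their sums are taken in $(-\pi,\pi]$, modulo $2\pi$. Let
\[
m=\max_j|k_j|,\qquad P=k_1+\dots+k_n,\qquad|\bk|^2=\sum_jk_j^2 .
\]
The norm $\|mK\|$ is comparable to the norm of the discrete gradient of $K$. The total momentum $P$ is a function of the operator $\tau_1$. It therefore acts on $L^2(\nu_\rho)$ as a bounded self-adjoint operator which commutes with $L_g$. In all estimates below, kernels are supported on $\{|P|\ge1/N\}$. In particular $m\ge1/(nN)$, so $m$ takes $O(\log N)$ dyadic values.

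\begin{lemma}\label{ltrace}
Let $\Delta\subseteq\bb X^n$ be defined by $p\ge0$ independent equations of the form $x_j-x_l=\mathrm{const}$, and let $c/N\le M\le\pi$.
\begin{itemize}
\item[a)] If $K$ is supported on $\{m\le M\}$, then $\|\one_\Delta K\|^2\le CM^p\|K\|^2$.
\item[b)] If $K$ is supported on $\{m\ge M\}$, then $\|\one_\Delta K\|^2\lesssim M^{\min\{p,2\}-2}\|mK\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The Fourier transform of the restriction of $K$ to $\Delta$ is an integral of $K$, times a phase, over $p$ of the momenta. Apply the Cauchy-Schwarz inequality. In a) the domain of integration has volume $O(M^p)$. In b) the integral of $m^{-2}$ is at most $C\int_{[-\pi,\pi]^p}(M^2+|q|^2)^{-1}dq$.
\end{proof}

The values of a kernel at the diagonal points are at our disposal. As in \cite{LQSY}, we choose them by averaging.

\begin{lemma}\label{lext}
Every $u\in L^2(\nu_\rho)$ of mean zero can be written as $u=\sum_nI(u_n)$, where $u\mapsto u_n$ is linear, commutes with translations and satisfies
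\[
\|u_n\|\le C\|u\|,\qquad\|mu_n\|^2\le C\mc D(u).
\]
\end{lemma}

\begin{proof}
At a diagonal point, let $u_n$ be the average of its values at the non-diagonal points which have the same lanes and whose positions differ from the given ones by at most $n$. The first bound is clear.

The operator $L_0$ preserves degrees. Its Dirichlet form on $I(u_n)$ is the sum of the squared increments of $u_n$ over the edges of $\bb X^n$ with two non-diagonal endpoints. The increment over any other edge is an average of differences between non-diagonal points at bounded distance from that edge. By symmetry, these points may be regarded as subsets of $\bb X$. Matching their elements in increasing order on each lane, we join them by a bounded number of nearest-neighbor moves which respect exclusion. Each edge is used a bounded number of times, and the second bound follows.
\end{proof}

\subsection{The generator at long wavelengths}
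Let $T$ be multiplication by $\ii\sum_jv_{a_j}k_j$. For $K$ of degree $n$, define the kernel $A_+K$ of degree $n+1$ by
\begin{equation}\label{Aplus}
A_+K(\bk)=\frac2{\sqrt{n+1}}\sum_{j<l}\sum_a\ii(k_j+k_l)\,G^a_{a_ja_l}\,K\big((a,k_j+k_l),\bk^{jl}\big),
\end{equation}
where $\bk^{jl}$ lists the waves other than $j$ and $l$. Put $A_-=-A_+^*$. The next proposition says that the rest of the generator is no larger than a diffusion, up to logarithms.

\begin{proposition}\label{pgen}
For kernels $H$ and $K$ of any two degrees,
\[
\big|\<I(H),LI(K)\>-\<H,(T+A_++A_-)K\>\big|\lesssim\|mH\|\,\|mK\|.
\]
\end{proposition}

\begin{proof}
For $\phi:\bb X\to\bb R$ of finite support, let
\[
\Pi(\phi)=\prod_y\big(1+\phi(y)\sigma(y)\big)=1+\sum_{n\ge1}\frac{I(\phi^{\otimes n})}{\sqrt{n!}},
\]
and put $\nabla\phi(x,\alpha)=\phi(x+1,\alpha)-\phi(x,\alpha)$. Then
\[
(\tau_xr_\alpha)\nabla_{x,\alpha}\Pi(\phi)=\nabla\phi(x,\alpha)\,\tau_xj_\alpha\prod_{y\ne(x,\alpha),(x+1,\alpha)}\big(1+\phi(y)\sigma(y)\big).
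\]
Independence gives the identity of power series
\begin{equation}\label{genfun}
\<\Pi(\psi),L\Pi(\phi)\>=\prod_y\big(1+\phi(y)\psi(y)\big)\sum_{x,\alpha}\nabla\phi(x,\alpha)\,\tau_xB_\alpha(\phi,\psi),
\end{equation}
where $B_\alpha$ depends on finitely many coordinates. The left-hand side vanishes at $\psi=0$, because $\nu_\rho$ is invariant. We may thus subtract $B_\alpha(\phi,0)$ and assume that every monomial of $B_\alpha$ contains a factor $\psi$. Since $\Pi(\psi)\nu_\rho$ is the product measure with densities $\rho_\alpha+\sqrt{\chi_\alpha}\psi(x,\alpha)$,
\begin{equation}\label{flux}
B_\alpha(0,\psi)=J_\alpha(\psi)-J_\alpha(0)
\end{equation}
when $\psi$ is constant along each lane near the origin.

Write \eqref{genfun} as $e^{\<\psi,\phi\>}\sum_{p,p'\ge1}\mc B_{p,p'}$, where $\mc B_{p,p'}$ has degree $p$ in $\phi$ and $p'$ in $\psi$. Call a sum over all translates of a monomial a \emph{cluster}. Expanding $\exp\sum_y\{\log(1+\phi\psi)-\phi\psi\}$, we see that $\mc B_{p,p'}$ is a finite linear combination of products of clusters. In each product, one cluster contains a factor $\nabla\phi$ and a factor $\psi$. All the others have degree at least two in both $\phi$ and $\psi$.

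Tensor powers span a dense set of kernels. By polarization, $\<I(H),LI(K)\>$ is a finite sum of forms, one for each $\mc B_{p,p'}$. A product of $l$ clusters contributes at most
\begin{equation}\label{cluster}
C\,\|\one_{\Delta'}H\|\,\|\one_\Delta\nabla K\|,
\end{equation}
where $\Delta$ and $\Delta'$ are defined by $p-l$ and $p'-l$ equations. In particular the form is bounded on $\ell^2$. As $L$ raises degrees by a bounded amount, $I(K)$ lies in the domain of $L$. The same computation applies to $L^*$, whose mean current is $-J$. It gives a second expression for each $\mc B_{p,p'}$, in which the gradient falls on $\psi$.

Suppose that $p+p'\ge4$. Then $(p-l)+(p'-l)\ge2$. Decompose $H$ and $K$ according to the dyadic value of $m$. If $K$ has $m\asymp M$ and $H$ has $m\ge cM$, Lemma \ref{ltrace} shows that \eqref{cluster} is $\lesssim M\|K\|\|mH\|$. For the other pairs of dyadic values we use the second expression. Hence these terms are $\lesssim\|mH\|\|mK\|$.

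In $\mc B_{1,1}$ and $\mc B_{1,2}$, move all factors $\psi$ to the position of $\nabla\phi$, and replace the symbol $e^{\ii k}-1$ of $\nabla$ by $\ii k$. Each operation changes the form by at most $C\|mH\|\|mK\|$. For the second one, note that the symbols differ by $O(k^2)$ and that $|k|\le2m$ on both sides. By \eqref{flux}, the resulting forms are those of $T$ and $A_+$. The second expression of $\mc B_{2,1}$ gives $-A_+^*$ in the same way. The agreement of the two expressions of $\mc B_{1,1}$ to first order in $k$ is the symmetry of the Jacobian of $J$.
\end{proof}

\subsection{The resolvent equation}\label{s3.3}
Let $0<\lambda\le1$ and $|v|\le v_*=1+\max_a|v_a|$. Let $h=\sum_nI(h_n)$ have bounded degree, with kernels which vanish at the diagonal points and are supported on $\{|P|\ge1/N\}$. We consider the resolvent equation in the frame of velocity $gv$:
\begin{equation}\label{res}
(\lambda+\ii gvP-L_g)u=h .
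\end{equation}
Let $u_n$ be the kernels given by Lemma \ref{lext}, and $u_0=0$. They involve only the total momenta present in $h$. With $\mc E^2=\lambda\|u\|^2+\mc D(u)$, we have
\begin{equation}\label{energy}
\mc E^2\asymp\Re\<h,u\>,\qquad\sqrt\lambda\,\|u_n\|+\|mu_n\|\le C\mc E .
\end{equation}
The complex frequency of a state is
\[
\zeta=\lambda+\ii g\Big(vP-\sum_jv_{a_j}k_j\Big).
\]

\begin{proposition}\label{peq}
For every $n\ge1$,
\begin{equation}\label{eq}
\zeta u_n=h_n+gA_+u_{n-1}+gA_-u_{n+1}+Z_n,
\end{equation}
where, for $c/N\le M\le\pi$,
\begin{equation}\label{Zfine}
\big\|\one_{m\le M}(Z_n+|\bk|^2u_n)\big\|\lesssim\big(M^{3/2}+gM+\sqrt{\lambda M}\big)\,\mc E .
\end{equation}
In particular,
\begin{equation}\label{Z}
\|\one_{m\le M}Z_n\|\lesssim\big(M+\sqrt{\lambda M}\big)\,\mc E .
\end{equation}
For $n=1$ these statements hold for all $v\in\bb R$.
\end{proposition}

\begin{proof}
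Pair \eqref{res} with $I(H)$, where $H$ is a unit vector of degree $n$ supported on $\{m\le M\}$. Then $\<H,Z_n\>$ is the sum of three terms.

The first is $g$ times the errors in Proposition \ref{pgen}. Finitely many degrees contribute, so it is $\lesssim gM\mc E$.

The second is $\<H,(\lambda+\ii gvP)\one_{\mathrm{diag}}u_n\>$, which is absent for $n=1$. By Lemma \ref{ltrace} a), the part containing $\lambda$ is at most $C\lambda\sqrt M\|u_n\|\le C\sqrt{\lambda M}\,\mc E$. For the other part, decompose dyadically in $|P|$ and use Lemma \ref{ltrace} b) with $m\ge|P|/n$. This gives a bound $\lesssim g\|mH\|\|mu_n\|\le CgM\mc E$.

The third is $(1-g)\<I(H),L_0u\>$. Here $-\<I(H),L_0u\>$ is the sum of $\overline{\nabla H}\,\nabla u_n$ over the edges with two non-diagonal endpoints. By Lemma \ref{ltrace} a), adding the other edges changes it by at most $CM^{3/2}\mc E$. The sum over all edges has the symbol $|\bk|^2+O(m^4)$.
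\end{proof}

\section{The resolvent estimate}\label{s4}

We call functions $R_1,\dots,R_d:(0,\infty)\to(0,\infty)$ \emph{relaxation rates} for $L_g$ if they have the following two properties:
\begin{itemize}
\item[(R1)] $R_a(k)=k^2$ for $k\ge1$, and $t^{3/2}\le R_a(tk)/R_a(k)\le t^2$ for $k>0$ and $t\ge1$.
\item[(R2)] For $k\le1$, $R_a(k)$ is the largest of $k^2$ and the numbers $gk\,R_b^{-1}(gk)$, $b\in I_a$.
\end{itemize}
Here $R_b^{-1}$ is the inverse function. For $g=1$, \eqref{zdef} shows that we may take $R_a(k)=k^{z_a}$ on $(0,1]$. In general, for $b\in I_a$, $k\le1$ and $s=gk$,
\begin{equation}\label{powers}
s^{5/3}\le sR_b^{-1}(s)\le\min\{s^{3/2},R_a(k)\}.
\end{equation}
We attach two weights to a state:
\[
w=\max_jR_{a_j}(|k_j|),\qquad W=w+|\zeta| .
\]
They satisfy $cN^{-2}\le m^2\le w\le Cm^{3/2}$ and $W\le C$.

\begin{theorem}[Resolvent estimate]\label{tres}
Let $R_1,\dots,R_d$ be relaxation rates for $L_g$. In the setting of Section \ref{s3.3}, for every $\delta>0$ and $n\ge1$,
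\[
\mc E+\|W^{1/2}u_n\|\le CN^\delta\sum_j\|W^{-1/2}h_j\| .
\]
The constant depends only on the model, $\delta$, $n$ and the degree of $h$.
\end{theorem}

The proof has three parts. We first estimate the effect of splitting one wave into two. We then use the equation in degree $n$ to bound the states which oscillate faster than they are damped. Finally, in the renormalization step, we use the equation in degree $n+1$ to bound the others.

\subsection{Splitting estimates}
The operator $gA_+$ sends a \emph{parent} state to its \emph{children}, in which a wave $(a,k)$ is replaced by $(b,q)$ and $(b',k-q)$, with $G^a_{bb'}\ne0$. Within this subsection, $m',w',W',\zeta'$ refer to the child. We have $m'\ge\max\{m/2,|q|\}$ and
\begin{equation}\label{zetachild}
\zeta'=\zeta+\ii g\{(v_a-v_{b'})k+(v_{b'}-v_b)q\},
\end{equation}
except when $k-q\notin(-\pi,\pi]$, in which case $m'\ge\pi/2$.

Let $B$ be obtained from $gA_+$ by keeping only some class of splittings, and let $V\ge0$ be a weight on the children. The \emph{cost} of $B$ with weight $V$ is the following function of the parent: the maximum, over its waves $(a,k)$ and over $b,b'$, of
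\[
g^2k^2\int V\,dq,
\]
the integral being taken over the splittings which are kept. The Cauchy-Schwarz inequality, applied to the finitely many terms of \eqref{Aplus}, gives
\begin{equation}\label{cost}
\|V^{1/2}BK\|\le C\|\mathrm{cost}^{1/2}K\| .
\end{equation}

Fix $c_0>0$ such that $|v_a-v_b|\ge4c_0$ for $a\ne b$. A splitting is \emph{mixed} if $b\ne b'$. If $b=b'$, then $b\ne a$ by iv). In that case we call the splitting \emph{fast} if $|\zeta|\ge c_0g|k|$, and \emph{slow} otherwise. This decomposes $gA_+$ as $\Am+\Af+\As$.

\begin{lemma}\label{lsplit}
For $0\le\theta\le1/20$,
\begin{align}
\|W^{-1/2}\Am K\|&\lesssim\sqrt g\,\|mK\|,\label{mix}\\
\|m^{-1}\Af K\|&\le C\||\zeta|^{1/2}K\|,\label{fast}\\
\|W^{-1/2}w^{-\theta}\As K\|&\le C\|w^{1/2-2\theta/3}K\| .\label{slow}
\end{align}
\end{lemma}

\begin{proof}
For a mixed splitting, $\operatorname{Im}\zeta'$ is affine in $q$ on each of two intervals, with slope of order $g$. Since $W'\ge cN^{-2}+|\operatorname{Im}\zeta'|$, the cost with weight $1/W'$ is $\lesssim gk^2$.

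With weight $(m')^{-2}$, any splitting costs at most
\begin{equation}\label{crude}
Cg^2k^2/m .
\end{equation}
For a fast splitting this is at most $Cg|k|\le C|\zeta|$.

For a slow splitting we may assume $|k|\le1$, since otherwise all weights are of order one. Put $s=g|k|$. By \eqref{zetachild}, $W'\ge c\{s+R_b(|q|)\}$. By (R1), the cost with weight $(w')^{-2\theta}/W'$ is at most
\begin{equation}\label{slowcost}
Cs^2\int_{\bb R}\frac{R_b(|q|)^{-2\theta}}{s+R_b(|q|)}\,dq\le Cs^{1-2\theta}R_b^{-1}(s).
\end{equation}
By \eqref{powers}, this is at most $C\{sR_b^{-1}(s)\}^{1-4\theta/3}\le Cw^{1-4\theta/3}$.
\end{proof}

\subsection{Proof of the resolvent estimate}
Fix $0<\delta\le1$, put $\Lambda=N^\delta$ and $\eps=\delta/100$, and let $N$ be large. Define
\[
X_n=\|w^{1/2+\eps}u_n\|,\qquad Y_n=\|W^{1/2}w^{2\eps}u_n\|,\qquad\mc E_*=\mc E+\sum_j\|W^{-1/2}h_j\| .
\]
The small powers of $w$ will produce a gain each time we pass to shorter waves. Since $w\ge cN^{-2}$, they can be removed at a small price:
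\begin{equation}\label{price}
\|W^{1/2}u_n\|\le C\Lambda^{1/25}Y_n .
\end{equation}
By \eqref{Z} and $W\ge m^2+\lambda$,
\begin{equation}\label{source}
\|W^{-1/2}(h_n+Z_n)\|\lesssim\mc E_* .
\end{equation}
The term $gA_-u_n$ equals $-(\Am+\Af+\As)^*u_n$. By duality, Lemma \ref{lsplit} with $\theta=2\eps$ gives
\begin{equation}\label{dual}
\begin{gathered}
\|m^{-1}\Am^*u_n\|\lesssim\Lambda^{1/25}Y_n,\qquad
\|W^{-1/2}\Af^*u_n\|\le C\mc E,\\
\|w^{-1/2+4\eps/3}\As^*u_n\|\le CY_n .
\end{gathered}
\end{equation}

\begin{lemma}[Oscillating states]\label{lY}
For every $n\ge1$,
\[
Y_n\lesssim\Lambda\mc E_*+\Lambda^{-\eps/10}(X_{n-1}+X_n+Y_{n-1}+Y_{n+1}).
\]
\end{lemma}

\begin{proof}
The states with $W\le\Lambda m^2$ contribute at most $C\Lambda^{1/2}\mc E$ to $Y_n$. On all other states $m\le C\Lambda^{-1/2}$, and therefore $w\le C\Lambda^{-1/2}$. Among them, those with $|\zeta|\le w$ contribute at most $C\Lambda^{-\eps/2}X_n$.

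Let $\mc U=\{W>\Lambda m^2,\ |\zeta|>w\}$ be the remaining set, and let $V=W^{-1}w^{4\eps}\one_{\mc U}$. The contribution of $\mc U$ is at most $2\|V^{1/2}\zeta u_n\|$. We insert \eqref{eq}. The terms $h_n$ and $Z_n$ are covered by \eqref{source}. Since
\[
V^{1/2}\le C\min\big\{\Lambda^{-1/2}m^{-1},\ W^{-1/2},\ \Lambda^{-\eps/3}w^{-1/2+4\eps/3}\big\},
\]
\eqref{dual} gives $\|V^{1/2}gA_-u_{n+1}\|\lesssim\mc E+\Lambda^{-\eps/3}Y_{n+1}$. In the same way, \eqref{mix}, \eqref{fast} and \eqref{price} give
\[
\|V^{1/2}\Am u_{n-1}\|\lesssim\mc E,\qquad\|V^{1/2}\Af u_{n-1}\|\le C\Lambda^{-1/2+1/25}Y_{n-1}.
\]

Finally, consider a slow splitting whose child lies in $\mc U$, and put $s=g|k|$. By \eqref{zetachild}, the child has $w<|\zeta|\le Cs$. By \eqref{slowcost} and \eqref{powers}, the cost with weight $V$ is at most
\[
Cs^{4\eps}\,sR_b^{-1}(s)\le Cw^{1+12\eps/5},
\]
where $w$ now refers to the parent. The parent also has $w\le Cm\le C\Lambda^{-1/2}$. Hence $\|V^{1/2}\As u_{n-1}\|\le C\Lambda^{-\eps/10}X_{n-1}$.
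\end{proof}

\begin{lemma}[Renormalization step]\label{lX}
For every $n\ge1$,
\[
X_n\lesssim\Lambda\mc E_*+\Lambda^{-\eps/10}(Y_n+X_{n+1}+Y_{n+2}).
\]
\end{lemma}

\begin{proof}
The states with $w\le\Lambda m^2$ contribute at most $C\Lambda^{1/2}\mc E$ to $X_n$. Any other state has $m\le\Lambda^{-2}$, by (R1). By (R2), it contains a wave $(a,k)$ such that
\begin{equation}\label{dominant}
w=g|k|\,R_b^{-1}(g|k|)\quad\text{for some }b\in I_a .
\end{equation}
If $|\zeta|\ge c_0g|k|$, then $W\ge cw^{2/3}$ by \eqref{powers}. Such states contribute at most $C\Lambda^{-1/4}Y_n$.

The remaining states are covered by $O(\log N)$ sets, indexed by $a$, by $b\in I_a$ and by a dyadic number $\kappa$. Each set $\mc C$ consists of the states with $w>\Lambda m^2$ which contain a wave $(a,k)$ satisfying \eqref{dominant}, $\kappa\le|k|\le2\kappa$ and $|\zeta|<c_0g|k|$. We fix one non-empty set $\mc C$ and bound its contribution.

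\emph{Choice of the children.} Put $s=g\kappa$ and $q_0=R_b^{-1}(s)$. Define
\[
\ell=\begin{cases}1&\text{if }s>\Lambda^{1/2}q_0^2,\\ \Lambda^{1/4}&\text{otherwise,}\end{cases}\qquad q_1=q_0/\ell .
\]
The second case is the one in which mode $b$ is almost diffusive at wave number $q_0$. We have $q_0^2\le s\le q_0\le\Lambda^{-1}$ and $s\le\Lambda^{-2}$. On $\mc C$ we have $w\asymp sq_0$, and therefore
\begin{equation}\label{mbar}
\kappa\le m\le\bar m:=C(sq_0/\Lambda)^{1/2}\le C\Lambda^{-1/4}q_1 .
\end{equation}
Let $\mc C'$ be the set of children obtained from $\mc C$ by splitting a wave $(a,k)$ as above into $(b,q)$ and $(b,k-q)$, with $q_1\le q\le2q_1$. We call these two waves \emph{new} and the others \emph{old}. By \eqref{mbar}, the new waves are the two with the largest momenta. By \eqref{zetachild} and (R1), on $\mc C'$,
\begin{equation}\label{Cprime}
m\asymp q_1,\qquad W\le Cs,\qquad w\asymp R_b(q_1)\le s\ell^{-3/2}.
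\end{equation}

A state of $\mc C'$ has exactly one parent in $\mc C$. Indeed, merging any pair other than the new one leaves a momentum of order $q_1$. Merging the new pair into a mode other than $a$ gives $|\zeta|\ge3c_0s$, whereas $|\zeta|<2c_0s$ on $\mc C$. There is thus no cancellation in \eqref{Aplus}, and
\[
\|\one_{\mc C'}gA_+\one_{\mc C}u_n\|\ge cs\sqrt{q_1}\,\|\one_{\mc C}u_n\| .
\]
Since $w\asymp sq_0\le s^{3/2}$ on $\mc C$, the contribution of $\mc C$ to $X_n$ is at most
\[
C\beta\,\|\one_{\mc C'}gA_+\one_{\mc C}u_n\|,\qquad\beta=\ell^{1/2}s^{-1/2+3\eps/2}.
\]
Equation \eqref{eq} in degree $n+1$ reads
\begin{equation}\label{eqchild}
gA_+\one_{\mc C}u_n=\zeta u_{n+1}-(h_{n+1}+Z_{n+1})-gA_-u_{n+2}-gA_+\one_{\mc C^c}u_n .
\end{equation}
We estimate $\beta$ times the norm on $\mc C'$ of each term on the right.

\emph{Terms of higher degree.} If $\ell=1$, then $w\asymp s$ on $\mc C'$, and $\zeta u_{n+1}$ gives at most $Cs^{\eps/2}X_{n+1}$. If $\ell=\Lambda^{1/4}$, then $s\le\Lambda q_1^2$, and it gives at most $C\Lambda^{5/8}\mc E$.

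By \eqref{source}, \eqref{dual} and \eqref{Cprime}, the terms $h_{n+1}+Z_{n+1}$ and $\Af^*u_{n+2}$ give $\lesssim\ell^{1/2}\mc E_*$. The term $\Am^*u_{n+2}$ gives
\[
\lesssim\beta q_1\Lambda^{1/25}Y_{n+2}\le\big(q_0^2/(\ell s)\big)^{1/2}\Lambda^{1/25}Y_{n+2}\le\Lambda^{-1/8+1/25}Y_{n+2},
\]
by the choice of $\ell$. The term $\As^*u_{n+2}$ gives at most
\[
C\beta\,(s\ell^{-3/2})^{1/2-4\eps/3}\,Y_{n+2}\le Cs^{\eps/6}Y_{n+2}.
\]

\emph{Other parents.} It remains to treat the last term of \eqref{eqchild}. Its mixed part gives $\lesssim\ell^{1/2}\mc E$, by \eqref{mix}. In the rest, two waves of the same mode are merged. We use \eqref{cost} with weight $(\ell/s)\one_{\mc C'}$ and distinguish three cases.

If both waves are old, the cost is at most $C\ell\bar m^3/s\le C\ell q_0\bar m/\Lambda\le Cq_1^2$. The parent has $m\asymp q_1$, so this case gives at most $C\mc E$.

If one wave is old and the other is new, the integral in $q$ has range $O(\bar m)$. The cost is at most
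\[
C\ell g^2q_1^2\bar m/s\le Cgq_1\,q_0\bar m/s\le C\Lambda^{-1/2}gq_1 ,
\]
where we used $q_0^2\le s$. The merged wave has momentum of order $q_1$ and, by iv), a mode other than $b$. By \eqref{zetachild} and \eqref{mbar}, the parent has $W\ge cgq_1$.

If both waves are new, the merged wave has a mode other than $a$, so the parent has $W\ge cs$. The cost is at most $C\ell sq_1\le C\Lambda^{-1}s$.

In the last two cases the cost is at most $C\Lambda^{-1/2}W$. By \eqref{price}, they give at most $C\Lambda^{-1/4+1/25}Y_n$. Since $s\le\Lambda^{-2}$, all the bounds obtained are of the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tres}]
Let $M_n=\max_{j\le n}(X_j+Y_j)$. Lemmas \ref{lY} and \ref{lX} give
\[
M_n\lesssim\Lambda\mc E_*+\Lambda^{-\eps/10}M_{n+2}.
\]
Moreover $M_j\le CN\mc E$ for each $j$, by \eqref{energy} and $m\ge c/N$. Iterating $\lceil10/(\eps\delta)\rceil$ times yields $M_n\lesssim\Lambda\mc E_*$. By \eqref{price}, $\|W^{1/2}u_n\|\lesssim\Lambda^2\mc E_*$.

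Write $H=\sum_j\|W^{-1/2}h_j\|$. Then
\[
\mc E^2\le C\sum_j|\<h_j,u_j\>|\lesssim\Lambda^2(\mc E+H)H .
\]
Hence $\mc E\lesssim\Lambda^2H$ and $\|W^{1/2}u_n\|\lesssim\Lambda^4H$. As $\delta$ is arbitrary, this proves the theorem for large $N$. For bounded $N$ it follows from \eqref{energy}.
\end{proof}

\section{Proofs}\label{s5}

In this section $g=1$ and $R_a(k)=k^{z_a}$ for $k\le1$.

\subsection{Proof of Theorem \ref{t1}}
Fix a small $k\ne0$ and put $N=2/|k|$. Let $h=I(h_1)$, where $h_1$ is a unit vector of mode $a$ supported near $k$. As the support shrinks to $k$, $\<h,u\>$ converges to
\[
\mc G(\lambda,v)=\int_0^\infty e^{-\lambda t-\ii(v-v_a)kt}S_a(k,t)\,dt,
\]
because $S_a(\cdot,t)$ is continuous by \eqref{cone}. By stationarity, $S_a(k,\cdot)$ is the characteristic function of a probability measure $\mu$. The density at $(v-v_a)k$ of the convolution of $\mu$ with the Cauchy law of scale $\lambda$ is $\pi^{-1}\Re\mc G(\lambda,v)$. Plancherel's identity therefore gives
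\begin{equation}\label{planch}
\int_0^\infty e^{-2\lambda t}|S_a(k,t)|^2dt\le\sup_{v\in\bb R}\Re\mc G(\lambda,v).
\end{equation}

For $|v|\le v_*$, Theorem \ref{tres} gives $|\mc G(\lambda,v)|\le CN^\delta|k|^{-z_a}$. For $|v|>v_*$, let $\tilde u$ be the component of $u_1$ along mode $a$. On its support $|\zeta|\ge|k|/2$. By \eqref{eq}, \eqref{Z} and \eqref{crude},
\[
|k|\,\|\tilde u\|\lesssim1+|k|^{1/2}\mc E,\qquad\text{while}\qquad\mc E^2\le C\|\tilde u\| .
\]
Hence $|\mc G(\lambda,v)|\lesssim1/|k|$. Letting $\lambda\to0$ in \eqref{planch} proves the upper bound in \eqref{life}.

Now take $v=v_a$ and $\lambda=|k|^{z_a-\eps}$, with $0<\eps<1/2$. On the support of $h_1$ we have $\zeta=\lambda=o(|k|)$, so no splitting of these states is fast. Theorem \ref{tres} bounds $\mc E$ and $\|W^{1/2}u_2\|$ by $CN^\delta\lambda^{-1/2}$. Pairing \eqref{eq} with $h_1$ and using Lemma \ref{lsplit} and \eqref{Z}, we get
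\[
|\lambda\mc G(\lambda,v_a)-1|\lesssim N^\delta\lambda^{-1/2}\big(|k|^{z_a/2}+\sqrt{\lambda|k|}\big).
\]
This tends to zero if $\delta<\eps/2$. Thus $\int\lambda^2(\lambda^2+\omega^2)^{-1}\mu(d\omega)\to1$, which means that $\omega/\lambda\to0$ in $\mu$-probability. This proves \eqref{frozen}, and \eqref{frozen} implies the lower bound in \eqref{life}.\qed

\subsection{Proof of Theorem \ref{t2}}
Let $C_f(t)$ be the covariance $\bb E_\rho[f(\eta_t)f(\eta_0)]$ in case a), and the sum $\sum_x\bb E_\rho[\tau_xf(\eta_t)f(\eta_0)]$ in case b). Let $\widehat C_f$ be its Laplace transform, and let $z$ stand for $z_a$ or $z_f$. We first prove that, as $\lambda\to0$,
\begin{equation}\label{laplace}
\widehat C_f(\lambda)=\lambda^{1/z-1+o(1)}.
\end{equation}
Let $f_n$ be the kernels of $f$ which vanish at the diagonal points. They are trigonometric polynomials in the momenta. Expanding $\<\Pi(\psi),f\>$ shows that, at zero momenta, $f_1$ equals $\partial_a\varphi_f$ on mode $a$, and $f_2$ equals $\partial_b^2\varphi_f/\sqrt2$ on modes $(b,b)$. We take $v=0$.

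\emph{Upper bound.} In case a), let $N=1/\lambda$ and $h=\one_{|P|\ge\lambda}f$. The part $f-h$ contributes at most $\|f-h\|^2/\lambda=O(1)$ to $\widehat C_f(\lambda)$.

In case b), let $N=\lambda^{-5}$ and $h=\sqrt{2\pi N}\,\one_{1/N\le P\le2/N}f$. By \eqref{cone}, inserting $e^{\ii kx}$ in the sum which defines $C_f(t)$ changes it by $O(|k|(1+t)^2)$. In both cases, then,
\[
\widehat C_f(\lambda)=\Re\<h,u\>+O(1).
\]

We estimate $\sum_j\|W^{-1/2}h_j\|^2$. In case a), degrees at least two contribute $O(\log N)$, because $W\ge\lambda+m^2$. In degree one, a mode with non-zero velocity contributes $O(\log N)$. A mode $a$ with $v_a=0$ contributes at most
\[
C\int_{-\pi}^\pi\frac{(\partial_a\varphi_f)^2+q^2}{\lambda+|q|^{z_a}}\,dq\le C+C(\partial_a\varphi_f)^2\lambda^{1/z_a-1}.
\]
In case b), degree one contributes $O(1)$ because $f_1=O(|k|)$. Degrees at least three contribute $O(\log N)$, and so do pairs of distinct modes, by iii). The pair $(b,b)$ contributes at most $C+C(\partial_b^2\varphi_f)^2\lambda^{1/z_b-1}$. Theorem \ref{tres} now gives
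\begin{equation}\label{apriori}
\mc E^2+\|W^{1/2}u_j\|^2\le\lambda^{1/z-1-o(1)}\quad\text{for each }j .
\end{equation}
This is the upper bound in \eqref{laplace}. If no mode as in a) exists, the same computation gives $\widehat C_f(\lambda)\le\lambda^{-o(1)}$.

\emph{Lower bound.} Fix a small $\eps>0$ and put $q=\lambda^{1/z+\eps}$. In case a), let $H$ be the normalized indicator of the states $(a,k)$ with $q\le k\le2q$. In case b), choose $b$ which attains $z_f$, and let $H$ be the normalized indicator of the states $((b,k_1),(b,k_2))$ with $1/N\le P\le2/N$ and $q\le|k_1-k_2|\le2q$. Let $n$ be the degree of $H$. Then $|\<H,h_n\>|\ge c\sqrt q$, and on the support of $H$ we have $|\zeta|\le C\lambda$ and $w\asymp q^z$.

Pair \eqref{eq} with $H$. By \eqref{energy}, \eqref{Z} and \eqref{fast}, the terms $\zeta u_n$, $Z_n$ and $\Af^*u_{n+1}$ give $\lesssim\sqrt\lambda\,\mc E$. So does $A_+u_1$ in case b), since $|P|\le C\lambda$. The remaining terms are bounded by \eqref{mix}, \eqref{slow} and \eqref{apriori}. We obtain
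\[
\sqrt q\lesssim\sqrt\lambda\,\mc E+q^{z/2}\lambda^{(1/z-1)/2-o(1)}=\sqrt\lambda\,\mc E+\sqrt q\,\lambda^{\eps(z-1)/2-o(1)}.
\]
Hence $q/\lambda\lesssim\mc E^2$. Since $\eps$ is arbitrary, \eqref{laplace} follows.

\emph{From Laplace transforms to variances.} Write $C_f(t)=\int e^{\ii\omega t}\mu(d\omega)$ with $\mu\ge0$, so that $\widehat C_f(\lambda)=\int\lambda(\lambda^2+\omega^2)^{-1}\mu(d\omega)$. The quantity in the theorem is $\int4\omega^{-2}\sin^2(\omega t/2)\,\mu(d\omega)$. It lies between $ct^2\mu([-1/t,1/t])$ and $Ct\,\widehat C_f(1/t)$, and the upper bounds follow. For the lower bounds, note that
\[
\widehat C_f(\lambda)\le\lambda^{-1}\mu([-1/t,1/t])+2\lambda t\,\widehat C_f(1/t).
\]
For $\lambda=t^{-1-\eps}$, \eqref{laplace} shows that the last term is negligible compared with the left-hand side. Therefore $\mu([-1/t,1/t])\ge t^{-(1+\eps)/z-o(1)}$ for every $\eps>0$.\qed

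\section{Weakly asymmetric lattice gases}\label{s6}

\subsection{Stable scaling limits}
In this section we assume that $I_a\ne\emptyset$ for every $a$, as in the example \eqref{twolane}. At fixed rates all modes are then golden. We consider the generator $L_g$ with $g=N^{-\gamma}$. Its structure function $S_a^g$ is defined as before, with $gv_a$ in place of $v_a$.

Define the mode-coupling symbols by $\Psi_a^0(k)=k^2$ and
\begin{equation}\label{Psi}
\Psi_a^{l+1}(k)=2k^2\sum_{b\in I_a}(G^a_{bb})^2\int_{\bb R}\frac1{\ii(v_a-v_b)k+2\Re\Psi_b^l(q)}\,\frac{dq}{2\pi}.
\end{equation}
The integrals are explicit. If $\Re\Psi_b^l(q)=C_b|q|^z$, then
\begin{equation}\label{Psiexplicit}
\Psi_a^{l+1}(k)=-\sum_{b\in I_a}\frac{2(G^a_{bb})^2\,\{\ii(v_a-v_b)k\}^{1+1/z}}{z\sin(\pi/z)\,(2C_b)^{1/z}\,(v_a-v_b)^2},
\end{equation}
with the principal branch of the power. Thus $e^{-\Psi_a^l}$ is the characteristic function of a stable law of index $F_{l+3}/F_{l+2}$. For two lanes and $l\ge1$, this law is totally skewed.

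\begin{theorem}\label{t3}
Let $j\ge4$ and $F_j<1/\gamma<F_{j+1}$. Put $g=N^{-\gamma}$ and
\[
\theta=\frac{F_j}{F_{j-1}}+\gamma\Big(1+\frac{(-1)^j}{F_{j-1}}\Big).
\]
Then, for every mode $a$,
\[
\lim_{N\to\infty}S_a^g(k/N,tN^\theta)=\exp\{-t\Psi_a^{j-3}(k)\},
\]
locally uniformly in $k\ne0$ and $t\ge0$. The limit is stable of index $F_j/F_{j-1}$.
\end{theorem}

\begin{remark}
In \eqref{Psiexplicit}, the recursion for the vector $(\log C_b)_b$ is a contraction with constant $1/z\le2/3$, and its coefficients converge as $l\to\infty$. Hence $\Psi_a^l$ converges to a fixed point of \eqref{Psi} of index $(1+\sqrt5)/2$. This is the golden scaling function of \cite{SS,PSS}. By a diagonal argument, it is the limit of the rescaled structure function along a sequence $g=N^{-\gamma_N}$ with $\gamma_N\to0$.
\end{remark}

\subsection{The scales}
Let $y:\bb R\to\bb R$ equal $2x$ for $x\le3$, and be affine between the points $y(F_n)=F_{n+1}+1$, $n\ge4$. Its slope on $[F_n,F_{n+1}]$ is $F_n/F_{n-1}$. The Fibonacci recursion gives
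\[
y(x)=\min\{2x,\ 1+x+y^{-1}(1+x)\},\qquad x\ge0,
\]
where the first entry is strictly smaller for $x<3$ and the second for $x>3$. Hence $R(g^x)=g^{y(x)}$ defines relaxation rates for $L_g$, the same for every mode.

Let $p=j-3$, and define
\[
\kappa_0=1/N,\qquad\kappa_{i+1}=R^{-1}(g\kappa_i),\qquad w_i=R(\kappa_i).
\]
For $i\le p$ we have $\kappa_i=g^{x_i}$ with $F_{j-i}<x_i<F_{j-i+1}$. In particular $2<x_p<3$. Cassini's identity $F_{j+1}F_{j-1}-F_j^2=(-1)^j$ gives $w_0=N^{-\theta}$.

We write $X\ll Y$ if $X\le N^{-c}Y$ for some $c>0$ and all large $N$. For $i\le p$ we have $\kappa_i\ll\kappa_{i+1}\ll1$ and $w_{i+1}=g\kappa_i$. Moreover,
\begin{equation}\label{scales}
\kappa_i^2\ll w_i=g\kappa_i\kappa_{i+1}\quad(i<p),\qquad g\kappa_p\kappa_{p+1}\ll w_p=\kappa_p^2 .
\end{equation}
So $p$ splittings lead from the scale of observation to a scale on which diffusion dominates.

\subsection{Proof of Theorem \ref{t3}}
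Fix a mode $a_0$, a number $\lambda_0>0$ and a compact set $\mc K\subset\bb R\setminus\{0\}$. In \eqref{res} take $v=v_{a_0}$, $\lambda=\lambda_0w_0$ and $h=I(h_1)$, where $h_1$ has mode $a_0$, support in $\mc K/N$ and norm $\sqrt{w_0}$. Theorem \ref{tres}, with $N$ replaced by a multiple of itself, gives
\begin{equation}\label{weakbound}
\mc E+\|W^{1/2}u_n\|\le N^{o(1)}\quad\text{for each }n .
\end{equation}
From now on, all states have total momentum in $\mc K/N$.

Let $\mc T_0(\eps)$ be the set of states of degree one and mode $a_0$; their only wave is called \emph{active}. For $1\le i\le p$ and small $\eps>0$, let $\mc T_i(\eps)$ be the set of states of degree $i+1$ which consist of
\begin{itemize}
\item two \emph{active} waves of a common mode, with $N^{-\eps}\kappa_i\le|k|\le N^\eps\kappa_i$;
\item $i-1$ \emph{passive} waves, with $|k|\le N^\eps\kappa_{i-1}$.
\end{itemize}
The two active momenta add up to $O(N^\eps\kappa_{i-1})$. Therefore $|\zeta|\le CN^\eps w_i$ on $\mc T_i(\eps)$, and this also holds for $i=0$. On $\mc T_i(\eps)$, define
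\[
\Sigma_i=w_i\sum_{(a,k)\text{ active}}\Psi_a^{p-i}(k/\kappa_i).
\]
We have $cN^{-2\eps}w_i\le\Re\Sigma_i\le|\Sigma_i|\le CN^{2\eps}w_i$.

\begin{lemma}\label{lclosure}
For each $0\le i\le p$ there is $\eps_i>0$ such that
\[
\big\|\one_{\mc T_i(\eps_i)}\big(gA_-u_{i+2}+Z_{i+1}+\Sigma_iu_{i+1}\big)\big\|\le CN^{-\eps_i}\sqrt{w_i}.
\]
\end{lemma}

\begin{proof}
We argue by downward induction on $i$, and write $\mc T=\mc T_i(\eps)$. A constant $C$ in an exponent does not depend on the small parameters $\eps,\eps'$. By \eqref{weakbound},
\begin{equation}\label{uT}
\|\one_{\mc T}u_{i+1}\|\le N^{C\eps}w_i^{-1/2}.
\end{equation}
By \eqref{cost} and \eqref{weakbound}, a class of splittings contributes to $\|\one_{\mc T}gA_-u_{i+2}\|$ at most $N^{o(1)}$ times the square root of its largest cost on $\mc T$, with weight $1/W$. Up to a factor $N^{C\eps}$, these costs are as follows.
\begin{itemize}
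\item A mixed splitting costs at most $g\kappa_i^2\ll w_i$.
\item The splitting of a passive wave costs at most $g^2\kappa_{i-1}^2/\kappa_i=w_i^2/\kappa_i\ll w_i$, by \eqref{crude}.
\item Any other splitting is slow, since $w_i\ll g\kappa_i$. It costs at most $g\kappa_i\kappa_{i+1}$, by \eqref{slowcost}. If the new momenta lie outside the range $N^{-\eps'}\kappa_{i+1}\le|q|\le N^{\eps'}\kappa_{i+1}$, the same integral gives an additional factor $N^{-\eps'/2}$.
\end{itemize}

Let $i=p$, and take $\eps$ small. By \eqref{scales}, all three costs are $\ll w_p$. By \eqref{Zfine}, $\|\one_{\mc T}(Z_{p+1}+|\bk|^2u_{p+1})\|\ll\sqrt{w_p}$. Finally, $|\bk|^2-\Sigma_p=O(N^{2\eps}\kappa_{p-1}^2)$ on $\mc T$. Together with \eqref{uT}, this proves the lemma for $i=p$.

Now let $i<p$. We choose $\eps'$ small compared with $\eps_{i+1}$ and with the exponents implicit in $\ll$, and then $\eps$ small compared with $\eps'$. By \eqref{Z} and \eqref{scales}, $\|\one_{\mc T}Z_{i+1}\|\ll\sqrt{w_i}$.

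Let $\mc S$ be the set of children of $\mc T$ in which an active wave $(a,k)$ is replaced by $(b,k/2+q)$ and $(b,k/2-q)$, with $b\in I_a$ and $N^{-\eps'}\kappa_{i+1}\le|q|\le N^{\eps'}\kappa_{i+1}$. Put $B=\one_{\mc S}\,gA_+\one_{\mc T}$. The list of costs gives
\begin{equation}\label{window}
\|\one_{\mc T}gA_-u_{i+2}+B^*u_{i+2}\|\le N^{C\eps-\eps'/4}\sqrt{w_i},
\end{equation}
and \eqref{cost} gives $\|B\|^2\le N^{C\eps'}w_iw_{i+1}$.

A state of $\mc S$ has exactly one parent in $\mc T$. We bound the cost of its other parents with weight $\one_{\mc S}/w_{i+1}$, up to a factor $N^{C\eps'}$. If the merged pair is not the new one, the cost is at most $g^2\kappa_{i+1}^2\kappa_i/w_{i+1}=g\kappa_{i+1}^2$, and the parent has $W\ge cN^{-2\eps'}\kappa_{i+1}^2$. If the new pair is merged into a mode other than $a$, the cost is at most $g\kappa_i\kappa_{i+1}$, and the parent has $W\ge cN^{-\eps}g\kappa_i$. In both cases the cost is $\ll W$. By \eqref{weakbound},
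\[
\|\one_{\mc S}\,gA_+\one_{\mc T^c}u_{i+1}\|\ll\sqrt{w_{i+1}} .
\]
Since $\mc S\subseteq\mc T_{i+1}(\eps_{i+1})$, equation \eqref{eq} and the induction hypothesis give
\[
\big\|\one_{\mc S}(\zeta+\Sigma_{i+1})u_{i+2}-Bu_{i+1}\big\|\le N^{-c}\sqrt{w_{i+1}},
\]
where $c>0$ does not depend on $\eps$ or $\eps'$. On $\mc S$ we have $|\zeta+\Sigma_{i+1}|\ge\Re\Sigma_{i+1}\ge N^{-C\eps'}w_{i+1}$. Therefore
\begin{equation}\label{solved}
\big\|B^*u_{i+2}-B^*(\zeta+\Sigma_{i+1})^{-1}Bu_{i+1}\big\|\le N^{C\eps'-c}\sqrt{w_i}.
\end{equation}

Because parents in $\mc T$ are unique, $B^*(\zeta+\Sigma_{i+1})^{-1}B$ is a multiplication operator. By \eqref{Aplus}, its symbol is
\[
\sum_{(a,k)\text{ active}}2g^2k^2\sum_{b\in I_a}(G^a_{bb})^2\int\frac1{\zeta+\Sigma_{i+1}}\,\frac{dq}{2\pi},
\]
where the denominator is evaluated at the child and $q$ runs over the range which defines $\mc S$. By \eqref{zetachild} and $\Psi_b^l(-q)=\overline{\Psi_b^l(q)}$, the denominator equals
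\[
\ii g(v_a-v_b)k+2w_{i+1}\Re\Psi_b^{p-i-1}(q/\kappa_{i+1}),
\]
with a relative error at most $N^{C\eps'}(w_i/w_{i+1}+\kappa_i/\kappa_{i+1})\ll1$. After this replacement, extending the integral to $\bb R$ changes the symbol by at most $N^{C\eps-\eps'/2}w_i$. Since $w_{i+1}=g\kappa_i$ and $w_i=g\kappa_i\kappa_{i+1}$, formula \eqref{Psi} shows that the result is exactly $\Sigma_i$. Combining this with \eqref{uT}, \eqref{window} and \eqref{solved} completes the induction.
\end{proof}

On $\mc T_0$ we have $\zeta=\lambda$. Lemma \ref{lclosure} with $i=0$ and equation \eqref{eq} show that $(\lambda+\Sigma_0)u_1-h_1$ has norm $o(\sqrt{w_0})$ on $\mc T_0$, uniformly in $h_1$. Letting the support of $h_1$ shrink to a point $k/N$, we obtain
\[
\lim_{N\to\infty}\int_0^\infty e^{-\lambda_0t}S_{a_0}^g(k/N,tN^\theta)\,dt=\frac1{\lambda_0+\Psi_{a_0}^p(k)}
\]
for every $\lambda_0>0$, locally uniformly in $k\ne0$.

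As a function of $t$, the structure function is the characteristic function of a probability measure. The last display says that the Stieltjes transforms of these measures converge, along a half-line, to that of a Cauchy law. The measures therefore converge weakly, and their characteristic functions converge locally uniformly to that of the Cauchy law, which is $\exp\{-t\Psi_{a_0}^p(k)\}$ for $t\ge0$. This proves Theorem \ref{t3}.\qed

\end{document}
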